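\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage[hidelinks]{hyperref}
\usepackage[a4paper,margin=2.6cm]{geometry}

\declaretheorem[name=Theorem]{thm}
\declaretheorem[name=Lemma,sibling=thm]{lem}
\declaretheorem[name=Corollary,sibling=thm]{cor}
\declaretheorem[name=Question,sibling=thm]{ques}

\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\Hf}{\mathcal H_f}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}

\title[Shannon capacity does not bound assisted capacity]{Shannon capacity does not bound entanglement-assisted zero-error capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that no function $f$ satisfies $\Theta^*(G)\le f(\Theta(G))$ for all
graphs $G$, where $\Theta$ is the Shannon capacity and $\Theta^*$ is its
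entanglement-assisted version. In fact, for all integers $7\le m\le k$ some
graph has $\Theta=m$ and $\Theta^*=k$. So a classical channel with a zero-error
capacity below three bits can acquire an arbitrarily large one through shared
entanglement. Leung, Man\v{c}inska, Matthews, Ozols and Roy asked in 2010
whether the ratio of the two capacities can be arbitrarily large; our answer
is that it can, even with the denominator fixed. The graphs are defined by
many alternating forms at once. They also show that the assisted zero-error
capacity of such a channel can equal its ordinary capacity, and that the
fractional Haemers bound over $\F_2$ does not bound the one in any other
characteristic.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

All graphs are finite, simple and nonempty, and all logarithms are binary.

Two vertices $v,w$ of a graph $G$ are \emph{confusable}, written $v\simeq w$,
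if they are equal or adjacent. The \emph{strong power} $G^{\boxtimes n}$ is the
graph on $V(G)^n$ in which two words are confusable when they are confusable in
every coordinate. An \emph{assisted code} for $G$ with $s$ messages consists of
positive semidefinite complex matrices $\rho$ and $\rho_\mu^v$ of a common
finite size, for $\mu\in[s]$ and $v\in V(G)$, such that $\tr\rho=1$ and
\begin{equation}\label{eq:code}
 \sum_{v\in V(G)}\rho_\mu^v=\rho\quad\text{for all }\mu,
 \qquad\qquad
 \rho_\mu^v\rho_\nu^w=0\quad\text{if }\mu\ne\nu\text{ and }v\simeq w.
\end{equation}
Let $\alpha(G)$ be the independence number of $G$, and let $\alpha^*(G)$ be the
largest number of messages of an assisted code. The \emph{Shannon capacity} and
the \emph{entanglement-assisted Shannon capacity} of $G$ are
\[
 \Theta(G)=\sup_n\alpha(G^{\boxtimes n})^{1/n}
 \qquad\text{and}\qquad
 \Theta^*(G)=\sup_n\alpha^*(G^{\boxtimes n})^{1/n}.
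\]

The \emph{confusability graph} $G$ of a classical channel $\mathcal N$ joins
two inputs if they can produce the same output. The best rate at which
$\mathcal N$ transmits without any error is $C_0(\mathcal N)=\log\Theta(G)$
\cite{Shannon56}. If sender and receiver share a finite-dimensional entangled
state, this rate becomes $C_0^*(\mathcal N)=\log\Theta^*(G)$, see
\cite{CLMW10,BBLPS15}. By \cite{Beigi10,DSW13} and \cite{Lovasz79}, the
Lov\'asz number $\vartheta$ satisfies
\begin{equation}\label{eq:sandwich}
 \Theta(G)\le\Theta^*(G)\le\vartheta(G)\le\chi(\overline G),
\end{equation}
where $\chi(\overline G)$ is the least number of cliques partitioning $V(G)$.

Entanglement does not change the ordinary capacity $C(\mathcal N)$ of a
classical channel \cite{BSST02}. In contrast, Cubitt, Leung, Matthews and Winter
\cite{CLMW10} found graphs with $\alpha<\alpha^*$, and Leung, Man\v{c}inska,
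Matthews, Ozols and Roy \cite{LMMOR12} found graphs with $\Theta<\Theta^*$. The
conclusion of the latter paper asks whether $C_0^*/C_0$ can be arbitrarily
large, and whether $\Theta^*<\vartheta$ can occur. Li \cite{Li26} has recently
answered the second question. Our main result answers the first, and shows
moreover that $\Theta^*$ admits no upper bound at all in terms of $\Theta$.

\begin{restatable}{thm}{mainthm}\label{thm:main}
For all integers $7\le m\le k$ there is a graph $G$ with
\[
 \alpha(G)=\Theta(G)=m\qquad\text{and}\qquad\alpha^*(G)=\Theta^*(G)=k.
\]
In particular, no function $f:\mathbb R\to\mathbb R$ satisfies
$\Theta^*(G)\le f(\Theta(G))$ for all graphs $G$.
\end{restatable}

The proof of Theorem~\ref{thm:main} occupies Section~\ref{sec:gap}. Its
use of many alternating forms parallels a construction of Asensio, Garc\'ia-Marco and Knauer
\cite[Section~3.1]{AGK26}. To separate the chromatic number of zero-divisor
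graphs superpolynomially from their clique number, they replace the single
alternating form of a symplectic graph by many forms $B_1,\dots,B_t$ over
$\F_2$. They bound independent sets through the linear independence of products
$\prod_i(1+B_i(u,\cdot))$, and they control cliques by the choice of a linear
map. Our graphs are similarly related to the symplectic graph on $\F_2^6$, which is
the first example of \cite{LMMOR12}. Taking products would make the bound grow
with the number of forms, so we arrange the forms as the entries of a matrix
and apply the fractional Haemers bound \cite{Haemers79,Blasiak13,BC19}. This
yields a constant because our forms are indexed by a large box of monomials,
which is almost invariant under multiplication by a fixed monomial. Such boxes
are used for the same purpose in interference alignment \cite{CJ08}.

For the assisted code we use the protocol of \cite{CLMW10} with orthogonal
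bases of quadratic phases, as in \cite{CCKS97}. Their configuration is modeled
on Mermin's pentagram \cite{Mermin93}. The main step is to choose one linear
functional that produces the right signs for all $\binom k2$ pairs of bases
together. Here we use that squaring is additive in characteristic two and
yields only even exponents, in the spirit of the anisotropy argument of
Papadakis and Petrotou \cite{PP20}.

Let us compare Theorem~\ref{thm:main} with the separations in the literature.
The symplectic graph on $\F_2^6$ has $(\Theta,\Theta^*)=(7,9)$, and the
orthogonality graph of the root system $E_8$ has $\Theta\le9$ and $\Theta^*=15$
\cite{LMMOR12}. Bri\"et, Buhrman and Gijswijt \cite{BBG13} and Bri\"et, Buhrman,
Laurent, Piovesan and Scarpa \cite{BBLPS15} obtained further examples from
distance graphs on $\{0,1\}^n$, in which both $C_0$ and $C_0^*$ are linear in
$n$. In all these cases $C_0^*/C_0$ is at most an absolute constant. Larger
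symplectic graphs cannot give Theorem~\ref{thm:main} either: the one on
$\F_2^{2n}$ has $\Theta=2n+1$ \cite{Peeters96} and is covered by $2^n+1$
cliques \cite{LMMOR12}.

Our graphs have $2^{k^{O(\log\log k)}}$ vertices, see
Corollary~\ref{cor:size}, and we have no reason to think that this is optimal.

\begin{ques}
How many vertices does a graph with $\Theta\le7$ and $\Theta^*\ge k$ need?
\end{ques}

The construction has three further consequences, which are proved in
Section~\ref{sec:examples}. First, a bounded Shannon capacity places no
restriction whatsoever on the assisted independence numbers of the powers of a
graph.

\begin{restatable}{thm}{universalthm}\label{thm:universal}
For every graph $H$ and every $\varepsilon>0$ there is a graph $G$ with
$\Theta(G)\le6+\varepsilon$ and
$\alpha^*(G^{\boxtimes n})=\alpha^*(H^{\boxtimes n})$ for all $n\ge1$. In
particular, $\Theta^*(G)=\Theta^*(H)$.
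\end{restatable}

A graph with $\Theta<2$ is complete and has $\Theta^*=1$. Hence the number in
the next question lies between $2$ and $6$. We have not been able to determine
it.

\begin{ques}
What is the infimum of all $c$ such that $\Theta^*$ is unbounded on the graphs
with $\Theta\le c$?
\end{ques}

Second, every channel satisfies $C_0\le C_0^*\le C$, and \cite{LMMOR12} gives a
channel with $C_0=\log7$ and $C_0^*=C=\log9$. Entanglement can close a gap of
any size in this way.

\begin{restatable}{thm}{channelthm}\label{thm:channel}
For every integer $k\ge2$ there is a channel $\mathcal N$ with finite alphabets
such that $C_0(\mathcal N)<\log7$ and
$C_0^*(\mathcal N)=C(\mathcal N)=\log k$.
\end{restatable}

Third, Bukh and Cox \cite{BC19} proved that the fractional Haemers bounds
$\Hf(G;\K)$ over fields $\K$ of different characteristics can have an
arbitrarily large ratio. In their examples both values tend to infinity. We can
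keep the smaller one bounded.

\begin{restatable}{thm}{haemersthm}\label{thm:haemers}
For every integer $k\ge2$ there is a graph $G$ with $\Hf(G;\F_2)<7$ and
$\Hf(G;\K)=k$ for every field $\K$ of characteristic different from $2$.
\end{restatable}

\section{An unbounded gap}\label{sec:gap}

This section is devoted to Theorem~\ref{thm:main}. We begin with the rank bound
that will keep the Shannon capacity small.

Let $\K$ be a field and $r\ge1$. An \emph{$r$-representation} of a graph $G$
over $\K$ is a block matrix $M=(M_{vw})_{v,w\in V(G)}$ with blocks in
$\K^{r\times r}$ such that $M_{vv}=I_r$ for all $v$, and $M_{vw}=0$ whenever
$v\not\simeq w$. The \emph{fractional Haemers bound} $\Hf(G;\K)$ is the infimum
of $\rank(M)/r$ over all $r$ and all $r$-representations $M$. The next lemma is
due to Blasiak \cite{Blasiak13}, see also \cite[Theorem~1]{BC19}. We include
its short proof.

\begin{lem}\label{lem:haemers}
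Every graph $G$ and every field $\K$ satisfy $\Theta(G)\le\Hf(G;\K)$.
\end{lem}

\begin{proof}
Let $M$ be an $r$-representation and let $S$ be an independent set of
$G^{\boxtimes n}$. The block of $M^{\otimes n}$ belonging to two words
$(v_1,\dots,v_n)$ and $(w_1,\dots,w_n)$ is
$M_{v_1w_1}\otimes\dots\otimes M_{v_nw_n}$. It is an identity matrix if the
words are equal, and it is zero if they are not confusable. So the blocks
indexed by $S\times S$ form an identity matrix of size $|S|r^n$, and
$|S|r^n\le\rank(M)^n$.
\end{proof}

We now construct the graphs. Fix integers $k\ge2$ and $D\ge1$, and put
$d=2\lceil\log k\rceil$. The following standard Sidon set serves to keep the
number of variables small.

\begin{lem}\label{lem:sidon}
There are $e_1,\dots,e_k\in\F_2^d$ whose sums $e_i+e_j$, for $i<j$, are nonzero
and pairwise distinct.
\end{lem}

\begin{proof}
Take distinct elements $z_1,\dots,z_k$ of the field of order $2^{d/2}$, and
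regard $e_i=(z_i,z_i^3)$ as a vector in $\F_2^d$. For $i<j$ we have
$e_i+e_j=(z,\,z^3+zz_iz_j)$ with $z=z_i+z_j\ne0$. This vector determines the
sum and the product of $z_i$ and $z_j$, and therefore the pair $\{i,j\}$.
\end{proof}

Let $R=\F_2[X_1,\dots,X_d]$, and let $t_i\in R$ be the square-free monomial
with exponent vector $e_i$. For $n\ge0$, let $R_n\subseteq R$ be the span of the
monomials in which every variable has exponent at most $n$, and put
\[
 T_n=R_n\oplus R_{n+1}\oplus R_{n+2}\subseteq R^3.
\]
We write elements of $R^3$ as $x=(x_0,x_1,x_2)$. Note that $\dim R_n=(n+1)^d$,
and that $\lambda x\in T_{n+n'}$ for $\lambda\in R_n$ and $x\in T_{n'}$. Set
\[
 V=T_{2D}\qquad\text{and}\qquad\tau_i=(1,t_i,t_i^2)\in T_0\quad(i\in[k]).
\]
Duals of vector spaces are taken over $\F_2$. On $T_0\oplus V^*$ we define an
alternating $\F_2$-bilinear map $B$ with values in $R_{2D}^*$ by
\begin{equation}\label{eq:B}
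 B\bigl((\tau,a),(\sigma,b)\bigr)(\lambda)=a(\lambda\sigma)+b(\lambda\tau)
 \qquad(\lambda\in R_{2D}).
\end{equation}
In coordinates, $B$ consists of one alternating form for each monomial of
$R_{2D}$. If there were no variables, it would be the standard symplectic form
on $\F_2^6$.

Let $\ell\in R_{2D}^*$ be the functional that extracts the coefficient of
$(X_1\cdots X_d)^D$. The graph $G_{k,D}$ has vertex set $[k]\times V^*$, and its
nonconfusable pairs are given by
\begin{equation}\label{eq:graph}
 (i,a)\not\simeq(j,b)
 \quad\Longleftrightarrow\quad
 i\ne j\ \text{ and }\ B\bigl((\tau_i,a),(\tau_j,b)\bigr)=\ell.
\end{equation}
For vertices $v=(i,a)$ and $w=(j,b)$ we abbreviate
$B((\tau_i,a),(\tau_j,b))$ to $B(v,w)$. The $k$ sets $\{i\}\times V^*$ are
cliques, which we call the \emph{fibers}.

\begin{lem}\label{lem:rank}
Let $r=(D+1)^d$. Then $G_{k,D}$ has an $r$-representation $M$ over $\F_2$ with
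\[
 \frac{\rank M}{r}\le6\Bigl(1+\frac2{D+1}\Bigr)^d.
\]
For $D=14d$ the right-hand side is less than $7$.
\end{lem}

\begin{proof}
We index the rows and columns of each block by the $r$ monomials of $R_D$. For
such a monomial $g$ put $\overline g=(X_1\cdots X_d)^D/g$, which is again a
monomial of $R_D$. For monomials $f,g\in R_D$ we have $f\overline g\in R_{2D}$,
and $\ell(f\overline g)=1$ exactly when $f=g$. Define
\[
 M_{vw}(f,g)=\ell(f\overline g)+B(v,w)(f\overline g).
\]
Since $B$ is alternating, $M_{vv}=I_r$. If $v\not\simeq w$, then $B(v,w)=\ell$
and so $M_{vw}=0$. Thus $M$ is an $r$-representation.

By \eqref{eq:B} we have $M=M'+M''$, where for $v=(i,a)$ and $w=(j,b)$
\[
 M'_{vw}(f,g)=\ell(f\overline g)+a(f\overline g\tau_j)
 \qquad\text{and}\qquad
 M''_{vw}(f,g)=b(f\overline g\tau_i).
\]
The first coordinate of $\overline g\tau_j$ is $\overline g$. Hence
$M'_{vw}(f,g)$ is the value of the linear functional
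$y\mapsto\ell(fy_0)+a(fy)$ on $T_D$ at the point $\overline g\tau_j\in T_D$. The
functional depends only on the row $(v,f)$, and the point depends only on the
column $(w,g)$. Therefore $\rank M'\le\dim T_D$. Likewise, $M''_{vw}(f,g)$ is
the value of the functional $y\mapsto b(\overline gy)$, which depends only on
the column, at the point $f\tau_i\in T_D$, which depends only on the row. It
follows that
\[
 \rank M\le2\dim T_D\le6(D+3)^d.
\]
Dividing by $r$ gives the stated bound. For $D=14d$ it is at most $6e^{1/7}$,
and $e^{1/7}<(1-\frac17)^{-1}=\frac76$.
\end{proof}

We turn to the assisted code. For distinct $i,j\in[k]$ put
\[
 p_{ij}=p_{ji}=(t_i+t_j)^2(t_i^2+t_it_j+t_j^2).
\]
The next lemma is the reason why $k$ can be arbitrarily large.

\begin{lem}\label{lem:functional}
There is an $\F_2$-linear map $\varphi:R\to\F_2$ such that
$\varphi(\lambda^2p_{ij})=\ell(\lambda)$ for all $\lambda\in R_{2D}$ and all
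distinct $i,j\in[k]$.
\end{lem}

\begin{proof}
Squaring is additive in $R$, so the map
\[
 \Phi:\bigoplus_{i<j}R_{2D}\to R,
 \qquad
 (\lambda_{ij})_{i<j}\mapsto\sum_{i<j}\lambda_{ij}^2p_{ij}
\]
is $\F_2$-linear. We claim that it is injective. From
$t_i^2+t_it_j+t_j^2=(t_i+t_j)^2+t_it_j$ we obtain
\[
 \lambda_{ij}^2p_{ij}
 =\bigl(\lambda_{ij}(t_i+t_j)^2\bigr)^2
 +t_it_j\bigl(\lambda_{ij}(t_i+t_j)\bigr)^2.
\]
Call the exponent vector of a monomial, reduced modulo $2$, its \emph{parity}.
Every monomial of a square has parity $0$. So all monomials of the first
summand have parity $0$, and all monomials of the second have parity $e_i+e_j$.
By Lemma~\ref{lem:sidon}, for each pair $i<j$ the part of parity $e_i+e_j$ in
the whole sum defining $\Phi$ is exactly
$t_it_j(\lambda_{ij}(t_i+t_j))^2$. Since $R$ is a domain and $t_i\ne t_j$, this
part vanishes only if $\lambda_{ij}=0$. The claim follows.

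We may thus define a linear functional on the image of $\Phi$ by sending
$\sum_{i<j}\lambda_{ij}^2p_{ij}$ to $\sum_{i<j}\ell(\lambda_{ij})$. Any linear
extension $\varphi$ of it to $R$ has the required property.
\end{proof}

Fix such a $\varphi$. For $i\in[k]$ and $x\in R^3$ define
\[
 Q_i(x)=t_ix_1x_2+t_i^2x_0x_2+t_i^3x_0x_1
 \qquad\text{and}\qquad
 L_i(x)=(x_0,\ x_1+t_ix_0,\ x_2+t_ix_1).
\]
The map $L_i$ is $R$-linear and injective. As $t_i\in R_1$, it sends the finite
space $V$ into itself, and so it permutes $V$.

\begin{lem}\label{lem:shift}
Let $i\ne j$ and $u=(1,\ t_i+t_j,\ t_i^2+t_it_j+t_j^2)\in T_0$. Then
$L_i(u)=\tau_j$ and $L_j(u)=\tau_i$, and for all $x\in R^3$ and $\lambda\in R$,
\[
 (Q_i+Q_j)(x+\lambda u)=(Q_i+Q_j)(x)+\lambda^2p_{ij}.
\]
\end{lem}

\begin{proof}
We have $u_1+t_iu_0=t_j$ and $u_2+t_iu_1=t_j^2$, so $L_i(u)=\tau_j$. Since $u$
is symmetric in $i$ and $j$, also $L_j(u)=\tau_i$.

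Next, $t_i^{n+1}+t_j^{n+1}=(t_i+t_j)u_n$ for $n=0,1,2$. Hence
$Q_i+Q_j=(t_i+t_j)N$, where
\[
 N(x)=u_0x_1x_2+u_1x_0x_2+u_2x_0x_1.
\]
Expanding, and then using characteristic two, we get
\begin{align*}
 N(x+\lambda u)
 &=N(x)+2\lambda(u_1u_2x_0+u_0u_2x_1+u_0u_1x_2)+3\lambda^2u_0u_1u_2\\
 &=N(x)+\lambda^2u_0u_1u_2.
\end{align*}
It remains to note that $(t_i+t_j)u_0u_1u_2=p_{ij}$.
\end{proof}

To each vertex $v=(i,a)$ of $G_{k,D}$ we assign the vector
$\psi_v\in\{1,-1\}^V\subseteq\mathbb R^V$ with entries
\begin{equation}\label{eq:psi}
 \psi_v(x)=(-1)^{\varphi(Q_i(x))+a(L_i(x))}\qquad(x\in V).
\end{equation}

\begin{lem}\label{lem:orthogonal}
If $v$ and $w$ are adjacent in $G_{k,D}$, then
$\langle\psi_v,\psi_w\rangle=0$. In particular, the vectors of each fiber form
an orthogonal basis of $\mathbb R^V$.
\end{lem}

\begin{proof}
Let $v=(i,a)$ and $w=(j,b)$. Then
$\langle\psi_v,\psi_w\rangle=\sum_{x\in V}(-1)^{\eta(x)}$, where
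\[
 \eta(x)=\varphi\bigl((Q_i+Q_j)(x)\bigr)+a(L_i(x))+b(L_j(x)).
\]
If $i=j$, then $a\ne b$. So $\eta=(a+b)\circ L_i$ is a nonzero linear
functional on $V$, and the sum vanishes.

Now let $i\ne j$. By \eqref{eq:graph} we have $B(v,w)\ne\ell$, so some
$\lambda\in R_{2D}$ satisfies
\[
 \ell(\lambda)+a(\lambda\tau_j)+b(\lambda\tau_i)=1.
\]
Take $u$ as in Lemma~\ref{lem:shift}. Then $\lambda u\in T_{2D}=V$, and
Lemmas~\ref{lem:shift} and~\ref{lem:functional} give, for every $x\in V$,
\[
 \eta(x+\lambda u)
 =\eta(x)+\varphi(\lambda^2p_{ij})+a(\lambda\tau_j)+b(\lambda\tau_i)
 =\eta(x)+1.
\]
Translation by $\lambda u$ thus permutes $V$ and changes the sign of every term
of the sum, which must therefore be zero.

The last assertion holds because a fiber is a clique with $|V^*|=|V|$ vertices.
\end{proof}

Let $P_v=\psi_v\psi_v^{\mathsf T}/|V|$ be the orthogonal projection onto the
line spanned by $\psi_v$. In these terms Lemma~\ref{lem:orthogonal} says that
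\begin{equation}\label{eq:projections}
 \sum_{a\in V^*}P_{(i,a)}=I\quad\text{for all }i\in[k],
 \qquad\qquad
 P_vP_w=0\quad\text{for adjacent }v,w.
\end{equation}

\begin{lem}\label{lem:assisted}
We have $\alpha^*(G_{k,D})=\Theta^*(G_{k,D})=k$.
\end{lem}

\begin{proof}
Put $\rho=I/|V|$. For $\mu\in[k]$, let $\rho_\mu^v=P_v/|V|$ if $v$ lies in the
$\mu$th fiber, and let $\rho_\mu^v=0$ otherwise. Confusable vertices in
different fibers are adjacent, so \eqref{eq:projections} implies
\eqref{eq:code}. Hence $\alpha^*(G_{k,D})\ge k$. The fibers partition the
vertex set into $k$ cliques, so $\Theta^*(G_{k,D})\le k$ by
\eqref{eq:sandwich}.
\end{proof}

It only remains to adjust the Shannon capacity to the prescribed value.

\mainthm*
\begin{proof}
Let $D=14d$. Obtain $G$ from $G_{k,D}$ by adding an independent set $S$ of $m$
new vertices, each of them adjacent to all vertices of $G_{k,D}$. Clearly
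$\alpha(G)\ge m$.

By Lemma~\ref{lem:rank}, the graph $G_{k,D}$ has an $r$-representation $M$ over
$\F_2$ of rank less than $7r\le mr$. Write $M=YZ$, where $Y$ has $mr$ columns
and $Z$ has $mr$ rows, and consider
\[
 \begin{pmatrix}Y\\ I_{mr}\end{pmatrix}
 \begin{pmatrix}Z& I_{mr}\end{pmatrix}
 =\begin{pmatrix}M&Y\\ Z&I_{mr}\end{pmatrix}.
\]
Index the last $m$ block rows and block columns by $S$. Two nonconfusable
vertices of $G$ lie either both in $G_{k,D}$ or both in $S$, so this matrix is
an $r$-representation of $G$. Its rank is at most $mr$, and
Lemma~\ref{lem:haemers} yields $m\le\alpha(G)\le\Theta(G)\le m$.

An assisted code for $G_{k,D}$ becomes one for $G$ if the new vertices receive
zero matrices. Thus $\alpha^*(G)\ge k$ by Lemma~\ref{lem:assisted}. Since
$m\le k$, we can add the vertices of $S$ to distinct fibers, which partitions
$V(G)$ into $k$ cliques. Now \eqref{eq:sandwich} gives
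$k\le\alpha^*(G)\le\Theta^*(G)\le k$.

Taking $m=7$, a function $f$ as in the statement would satisfy $f(7)\ge k$ for
every $k\ge7$, which is impossible.
\end{proof}

\begin{cor}\label{cor:size}
The graph in Theorem~\ref{thm:main} can be chosen with
$2^{k^{O(\log\log k)}}$ vertices. Its $k$ messages can be sent in one channel
use by projective measurements on $k^{O(\log\log k)}$ maximally entangled pairs
of qubits.
\end{cor}

\begin{proof}
With $D=14d$ and $d=2\lceil\log k\rceil$ we have
\[
 \dim V\le3(2D+3)^d=2^{O(d\log d)}=k^{O(\log\log k)},
\]
and $G$ has $k2^{\dim V}+m$ vertices.

Let the two parties share the state
$|V|^{-1/2}\sum_{x\in V}|x\rangle|x\rangle$, which consists of $\dim V$
maximally entangled pairs of qubits. To send $i$, the sender measures in the
basis of the $i$th fiber and feeds the outcome $v$ into the channel. As
$\psi_v$ is real, the receiver is left with the state $P_v$. The vertices of
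$G_{k,D}$ compatible with the channel output form a clique containing $v$. By
Lemma~\ref{lem:orthogonal} their vectors are pairwise orthogonal, so a
projective measurement reveals $v$, and with it $i$.
\end{proof}

\section{Further examples}\label{sec:examples}

We keep the notation of Section~\ref{sec:gap}. We first add edges to $G_{k,D}$
so that it imitates a given graph in the presence of entanglement. After that
we realize $G_{k,D}$ by a channel of ordinary capacity $\log k$, and we compute
its fractional Haemers bound outside characteristic two.

\subsection{Prescribed assisted capacities}\label{subsec:universal}

\universalthm*
\begin{proof}
If $H$ has a single vertex, take $G=H$. Otherwise let $V(H)=[k]$ with $k\ge2$,
and choose $D$ so large that $6(1+2/(D+1))^d\le6+\varepsilon$. Obtain $G$ from
$G_{k,D}$ by adding, for each edge $ij$ of $H$, all edges between the $i$th and
the $j$th fiber. Adding edges does not increase the Shannon capacity, so
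$\Theta(G)\le6+\varepsilon$ by Lemmas~\ref{lem:haemers} and~\ref{lem:rank}.

Write the vertices of $G^{\boxtimes n}$ as $(\mathbf i,\mathbf a)$ with
$\mathbf i\in[k]^n$ and $\mathbf a\in(V^*)^n$. If $\mathbf i\simeq\mathbf j$ in
$H^{\boxtimes n}$, then $(\mathbf i,\mathbf a)\simeq(\mathbf j,\mathbf b)$ for
all $\mathbf a$ and $\mathbf b$. So an assisted code
$(\rho_\mu^{(\mathbf i,\mathbf a)})$ for $G^{\boxtimes n}$ yields the assisted
code $\sigma_\mu^{\mathbf i}=\sum_{\mathbf a}\rho_\mu^{(\mathbf i,\mathbf a)}$
for $H^{\boxtimes n}$, and
$\alpha^*(G^{\boxtimes n})\le\alpha^*(H^{\boxtimes n})$.

For the reverse inequality, let $\sigma$ and $(\sigma_\mu^{\mathbf i})$ form an
assisted code for $H^{\boxtimes n}$, and put
\[
 \rho_\mu^{(\mathbf i,\mathbf a)}
 =|V|^{-n}\,\sigma_\mu^{\mathbf i}\otimes
 P_{(i_1,a_1)}\otimes\dots\otimes P_{(i_n,a_n)}.
\]
By \eqref{eq:projections}, for each $\mu$ these matrices add up to
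$|V|^{-n}\sigma\otimes I$, which has trace $1$. Suppose that $\mu\ne\nu$ and
$(\mathbf i,\mathbf a)\simeq(\mathbf j,\mathbf b)$. If
$\mathbf i\simeq\mathbf j$, then
$\sigma_\mu^{\mathbf i}\sigma_\nu^{\mathbf j}=0$. Otherwise, for some $h\in[n]$
the vertices $i_h$ and $j_h$ are distinct and nonadjacent in $H$. No edges were
added between their fibers, so $(i_h,a_h)$ and $(j_h,b_h)$ are adjacent already
in $G_{k,D}$, and $P_{(i_h,a_h)}P_{(j_h,b_h)}=0$. In both cases
$\rho_\mu^{(\mathbf i,\mathbf a)}\rho_\nu^{(\mathbf j,\mathbf b)}=0$, as
required by \eqref{eq:code}.
\end{proof}

\subsection{An explicit channel}\label{subsec:channel}

The ordinary capacity $C(\mathcal N)$ is the maximum, over all input
distributions, of the entropy of the output minus its conditional entropy given
the input.

\channelthm*
\begin{proof}
Let $D=14d$, and take the vertices of $G_{k,D}$ as inputs. On input $(i,a)$,
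the channel draws $j\in[k]\setminus\{i\}$ and $\lambda\in R_{2D}$ uniformly and
independently, and it outputs $(\{i,j\},\lambda,c)$, where
\[
 c=\begin{cases}
  a(\lambda\tau_j)&\text{if }i<j,\\
  a(\lambda\tau_j)+\ell(\lambda)+1&\text{if }i>j.
 \end{cases}
\]
Two inputs in the same fiber share their outputs with $\lambda=0$. For $i<j$,
the inputs $v=(i,a)$ and $w=(j,b)$ share an output exactly when
$a(\lambda\tau_j)=b(\lambda\tau_i)+\ell(\lambda)+1$ for some $\lambda$, that is,
when $B(v,w)\ne\ell$. Hence the confusability graph is $G_{k,D}$, and
Lemmas~\ref{lem:haemers}, \ref{lem:rank} and~\ref{lem:assisted} give
$C_0(\mathcal N)<\log7$ and $C_0^*(\mathcal N)=\log k$.

There are $k(k-1)|R_{2D}|$ triples $(\{i,j\},\lambda,c)$, and each input induces
the uniform distribution on $(k-1)|R_{2D}|$ of them. Therefore
$C(\mathcal N)\le\log k$, with equality if some input distribution makes the
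output uniform. The uniform input distribution does so. Indeed, the pair
$(\{i,j\},\lambda)$ is then uniform, and we condition on it. If $\lambda\ne0$,
then $c$ is a constant plus the value of a uniformly random functional at a
nonzero vector. If $\lambda=0$, then $c$ records which of the two equally
likely fibers contains the input. Either way $c$ is uniform.
\end{proof}

\subsection{Other characteristics}\label{subsec:fields}

The vectors \eqref{eq:psi} have integer entries, and their squared length is a
power of two. They can therefore be used over every field in which $2\ne0$. We
combine them with the tensor product argument of \cite{BC19}.

\haemersthm*
\begin{proof}
Let $G=G_{k,D}$ with $D=14d$. Lemma~\ref{lem:rank} gives $\Hf(G;\F_2)<7$. The
matrix with entry $1$ for two vertices in the same fiber and entry $0$
otherwise is a $1$-representation of rank $k$, so $\Hf(G;\K)\le k$.

Let $A=(\langle\psi_v,\psi_w\rangle)_{v,w}$, read as a matrix over $\K$. Its
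rank is at most $|V|$, and its diagonal entries equal $|V|$, which is nonzero
in $\K$. By Lemma~\ref{lem:orthogonal} we have $A_{vw}=0$ for adjacent $v,w$.
Now let $M$ be any $r$-representation of $G$ over $\K$. For $v\ne w$, at least
one of $A_{vw}$ and $M_{vw}$ vanishes. So the submatrix of $A\otimes M$ with
blocks $A_{vw}M_{vw}$ is a nonzero multiple of the identity matrix of size
$k|V|r$. It follows that
\[
 k|V|r\le\rank(A)\rank(M)\le|V|\rank(M),
\]
and hence $\Hf(G;\K)\ge k$.
\end{proof}

\subsection*{Statement on the use of AI}
This paper, including its proofs, was produced by an AI system. No step relies
on a computer calculation.

\end{document}
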